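\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\setR{\mathbb{R}}
\def\A{\mathcal{A}}
\def\M{\mathcal{M}}
\def\Act{\mathbb{S}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\area}{\operatorname{area}}
\newcommand{\len}{\operatorname{len}}

\title{Closed Characteristics on an Open Dense\\ Set of Energy Levels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the regular energy levels of a proper smooth Hamiltonian on $\setR^{2n}$ that carry no closed characteristic. By the almost existence theorem of Hofer--Zehnder and Struwe their energies form a set of measure zero. We prove that even the closure of this set has measure zero, so closed characteristics exist on an open dense set of levels. More precisely, the logarithm of the $C^1$--distance from a level to the hypersurfaces without closed characteristics is a locally integrable function of the regular energy. The same holds for displaceable sublevels in Liouville manifolds and closed symplectically aspherical manifolds. As an application of the method we obtain periodic orbits on an open dense set of energies for Tonelli Hamiltonians, and for magnetic flows below the Ma\~n\'e critical value.
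\end{abstract}

\section{Introduction}
\label{sec:introduction}

Let $(W,\Omega)$ be a symplectic manifold of dimension $2n$ and let $H:W\to\setR$ be a proper smooth function. Its Hamiltonian vector field is given by $\iota_{X_H}\Omega=dH$, and we write $\varphi_T$ for the flow. Fix an interval $[a,b]$ of regular values and set
\[
Z_s=H^{-1}(s),\qquad U=H^{-1}([a,b]).
\]
The kernel of $\Omega|_{Z_s}$ is spanned by $X_H$, so the closed characteristics of $Z_s$ are the periodic orbits of energy $s$. A nonconstant orbit is called $T$--periodic if it closes up at time $T>0$, whether or not $T$ is minimal. We fix a Riemannian metric with distance function $d$ and put $\|f\|_{C^1}=\sup_U(|f|+|df|)$.

\begin{definition}[Aperiodic Values]\label{def:aperiodic}
A value $s\in[a,b]$ is {\em aperiodic} if $Z_s$ has no closed characteristic. The {\em persistence radius} $\rho(s)$ is the supremum of all $r\in[0,1]$ such that every $G\in C^\infty(U)$ with $\|G-H\|_{C^1}<r$ has a periodic orbit in $G^{-1}(s)$.
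\end{definition}

The function $\rho$ vanishes at the aperiodic values. Adding constants to $G$ shows that it is $1$--Lipschitz.

The Weinstein conjecture asks for a closed characteristic on a single level of contact type. The holomorphic curve approach of Abbas, Cieliebak and Hofer \cite{ach}, continued by von Bergmann \cite{bergmann}, and the theorems of Taubes \cite{taubes} and Hutchings--Taubes \cite{ht} all concern stable levels. A stable level lies in a family of levels with conjugate characteristic foliations. Without stability aperiodic values do occur. Smooth examples in $\setR^{2n}$, $n\ge3$, come from the work of Ginzburg \cite{g95,g97} and Herman \cite{herman}, and Ginzburg and G\"urel gave a $C^2$ example in $\setR^4$ \cite{gg}.

On the other hand, in $\setR^{2n}$ the levels with a closed characteristic are dense by Hofer and Zehnder \cite{hz87} and have full measure by Struwe \cite{struwe}. This almost existence theorem has been extended to many manifolds \cite{hzbook,ms,g05,fh}. In $\setR^4$ Prasad found two orbits on almost every level \cite{prasad}. These results do not provide an interval of levels with periodic orbits. The aperiodic values form a $G_\delta$ set, so for all that they say a Baire generic level could be aperiodic. Ginzburg \cite{g01} raised the problem of how large the set of aperiodic values can be, noting that it is discrete in the known examples while the theorems only force measure zero.

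We show that this set is nowhere dense. Our main result is Theorem \ref{thm:main}. It states that for $W=\setR^{2n}$, and more generally for displaceable sublevels,
\[
\int_a^b|\log\rho(s)|\,ds<\infty .
\]
Thus $\{\rho>0\}$ is open and has full measure. Each of these levels has a closed characteristic, and so does every hypersurface $C^1$--close to it. Theorem \ref{thm:period} gives a sharp bound for the periods involved. The closure of the aperiodic values satisfies the Beurling--Carleson condition (Theorem \ref{thm:carleson}). This last result also holds for magnetic flows (Theorem \ref{thm:magnetic}), where it strengthens the almost existence theorems of Contreras \cite{contreras} and Asselle--Benedetti \cite{ab}.

The only symplectic topology we use is the following standard consequence of the existence of an action selector. It is due to Hofer and Zehnder in $\setR^{2n}$, to Schwarz for closed manifolds, and to Frauenfelder and Schlenk in the convex case; see also \cite{g05}.

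\begin{theorem}[\cite{hzbook,schwarz,fs}]\label{thm:selector}
Let $W$ be the completion of a Liouville domain, for example $\setR^{2n}$, or let $W$ be closed and symplectically aspherical. Let $D\subset W$ be compact with displacement energy $e<\infty$. Then for every smooth $K\ge0$, $K\not\equiv0$, with support in $D$, the time--one map of $K$ has a contractible fixed point with action in $(0,e]$. Here the action of a critical point $x$ of $K$ is $K(x)$.
\end{theorem}

We call $(W,H,[a,b])$ {\em displaceable} if Theorem \ref{thm:selector} applies to $D=\{H\le b\}$. In $\setR^{2n}$ this always holds, after possibly changing the sign of $H$.

\begin{definition}[Profiles]\label{def:profile}
A function $G\in C^\infty(U)$ is {\em admissible} if it has no critical points and agrees with $H$ near $\partial U$. A {\em profile} for $G$ is a smooth function $\tau:[a,b]\to[0,\infty)$ such that $\{\tau>0\}$ is an interval with closure in $(a,b)$, and $G$ has no $\tau(s)$--periodic orbit of energy $s$ for any $s$ in this interval. The {\em width} $w(G)$ is the supremum of $\int_a^b\tau\,ds$ over all profiles.
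\end{definition}

Testing $H$ against functions of $H$ is the idea of Hofer and Zehnder. The usual proof of almost existence keeps $\tau(s)$ below all periods at energy $s$. Here the graph of $\tau$ only has to miss the periodic orbits in the energy--period plane, and it may pass above them. It can rise and descend along aperiodic levels, and the problem is to travel horizontally from one such level to the next.

The proof has three steps. Sections \ref{sec:linearized} and \ref{sec:local} show that the energies and periods of almost closed orbits fill a set of very small area, which makes horizontal travel possible. The method there is Yomdin's approach to Sard's theorem and to volume growth \cite{y83,y87}, applied to the symplectic form. Section \ref{sec:global} builds the profiles and proves the main results. Section \ref{sec:magnetic} treats magnetic flows by a variant of Struwe's monotonicity argument in which the energy is an additional variable.

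We do not determine exactly which sets of aperiodic values occur. In particular we do not decide whether a Cantor set occurs, or whether the logarithm is optimal.

\section{The Linearized Flow}
\label{sec:linearized}

Unless stated otherwise, $C$ denotes a positive constant depending only on $(W,\Omega,H,[a,b])$ and the metric. It may change from line to line. Set $\Phi(x,T)=\varphi_T(x)$.

\begin{lemma}\label{lem:identity}
We have $\Phi^*\Omega=\Omega+dT\wedge dH$ on $W\times\setR$. In particular, suppose that $x$ and $\Phi(x,T)$ lie in one Darboux chart and put $u=\Phi(x,T)-x$. Then, with Euclidean norms,
\begin{equation}\label{eq:jacobian}
|dT\wedge dH(v,v')|\le|du(v)|\,|v'|+|v|\,|du(v')|+|du(v)|\,|du(v')| .
\end{equation}
\end{lemma}

\begin{proof}
On vectors tangent to $W$ the identity says that $\varphi_T$ is symplectic. For such a vector $v$ we also have
\[
\Phi^*\Omega(\partial_T,v)=\Omega(X_H,d\varphi_Tv)=dH(d\varphi_Tv)=dH(v).
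\]
In the chart $\Omega$ is constant and $d\Phi=dx+du$. Expanding $\Phi^*\Omega-\Omega$ gives (\ref{eq:jacobian}).
\end{proof}

The next lemma records the exponential bounds that are responsible for the logarithm in our results.

\begin{lemma}\label{lem:growth}
(i) On $H^{-1}([a-1,b+1])\times[0,T]$ the derivatives of $\Phi$ of orders $1,\dots,8n+4$ are bounded by $Ce^{CT}$.

(ii) Let $G\in C^\infty(U)$ have a $T$--periodic orbit of energy $s'$ along which $|G-H|+|dG-dH|\le\varepsilon$. Then for each $s\in[a,b]$ there is $x\in Z_s$ with
\[
d(\varphi_Tx,x)\le Ce^{CT}(\varepsilon+|s-s'|).
\]
\end{lemma}

\begin{proof}
The set $H^{-1}([a-1,b+1])$ is compact and invariant. Write $\varphi_T$ as a composition of at most $T+1$ maps $\varphi_t$ with $t\le1$. The chain rule gives (i).

For (ii) let $y(t)$ be the orbit. The path $t\mapsto\varphi_{T-t}(y(t))$ joins $\varphi_Ty(0)$ to $y(T)=y(0)$. Its velocity is $d\varphi_{T-t}(X_G-X_H)$, so its length is at most $Ce^{CT}\varepsilon$. We have $|H(y(0))-s|\le\varepsilon+|s-s'|$. Since $dH\neq0$ on $U$, the gradient line of $H$ leads from $y(0)$ to a point $x\in Z_s$ within length $C(\varepsilon+|s-s'|)$. Now apply (i).
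\end{proof}

\section{Local Theory for Almost Closed Orbits}
\label{sec:local}

For $L\ge0$ and $\delta>0$ consider the compact set
\[
\Lambda(L,\delta)=\{(H(x),T)\;:\;x\in U,\ L\le T\le L+1,\ d(\varphi_Tx,x)\le\delta\}.
\]
By Lemma \ref{lem:identity} the form $dT\wedge dH$ vanishes on every smooth family of periodic orbits. The set of periodic orbits may be very singular, however, and we need an estimate that does not depend on its structure.

We use the Yomdin--Gromov algebraic lemma \cite{gromov,burguet} in the following form. A semialgebraic set $S\subset[0,1]^m$ of dimension at most two is covered by the images of $N$ maps $\psi:(0,1)^l\to S$, $l\le2$, of class $C^2$, whose partial derivatives of orders one and two are bounded by $1$. The number $N$ depends only on $m$ and on the number and degrees of the polynomials describing $S$.

Put $m=2n+1$ and $k=4m$. Write $x=(p_1,q_1,\dots,p_n,q_n)$ and $\pi(x,T)=(p_1,T)$.

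\begin{lemma}\label{lem:cube}
Let $0<\delta\le1$ and $M\ge1$, and let $B\subset\setR^{2n}\times\setR$ be a closed cube of side at most $\delta^{1/k}$. Let $u:B\to\setR^{2n}$ be smooth, with derivatives of orders $1,\dots,k$ bounded by $M$, and assume that (\ref{eq:jacobian}) holds with $H=p_1$. Then
\[
\area\,\pi(\{|u|\le M\delta\})\le CM^2\delta^{1/2},
\]
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
After a translation $B\subset[0,1]^m$. Let $P$ be the Taylor polynomial of $u$ of degree $k-1$ at the center of $B$. Then $|u-P|\le C_1M\delta$ on $B$, with $C_1=C_1(n)$. The compact semialgebraic set
\[
S_0=\{y\in B\;:\;|P(y)|\le(1+C_1)M\delta\}
\]
contains $\{|u|\le M\delta\}$, and $|u|\le CM\delta$ on $S_0$.

Let $S$ consist of the lexicographically smallest point of $S_0$ in each fiber of $\pi$ that meets $S_0$. Then $\pi(S)=\pi(S_0)$. By the Tarski--Seidenberg theorem $S$ is semialgebraic, with a description whose size is bounded in terms of $n$. Since $\pi$ is injective on $S$, we have $\dim S\le2$. Cover $S$ by $N=N(n)$ maps $\psi$ as in the algebraic lemma. Those with $l\le1$ contribute no area.

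Suppose $l=2$ and put $g=u\circ\psi$. Then $|g|\le CM\delta$ and $|D^2g|\le CM$. From any point of the square we can move a distance $h=\sqrt\delta/4$ in one of the two directions parallel to a given axis. Taylor's formula therefore gives
\[
|\partial_ig|\le\frac{CM\delta}{h}+CMh\le CM\sqrt\delta,\qquad i=1,2.
\]
Apply (\ref{eq:jacobian}) with $v=\partial_1\psi$ and $v'=\partial_2\psi$. It shows that the Jacobian of $\pi\circ\psi$ is at most $CM^2\sqrt\delta$ in absolute value. The area formula gives the same bound for the area of the image. Now sum over the $N$ maps.
\end{proof}

The number of cubes needed to cover $U$ grows much more slowly than this bound decays. This gives the main estimate of the section.

\begin{theorem}\label{thm:area}
For all $L\ge0$ and $\delta>0$,
\[
\area\Lambda(L,\delta)\le Ce^{CL}\delta^{1/4}.
\]
In particular, the pairs $(s,T)$ for which $Z_s$ carries a $T$--periodic orbit form a set of measure zero in the plane.
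\end{theorem}

\begin{proof}
Since $dH\ne0$ on $U$, every point of $U$ has a Darboux chart in which $H$ is the coordinate $p_1$. Choose finitely many such charts, contained in $H^{-1}([a-1,b+1])$, and closed cubes in them that cover $U$. By Lemma \ref{lem:growth} there is $M$ with $1\le M\le Ce^{CL}$ that bounds the derivatives of $\Phi$ of orders $1,\dots,k$ in these charts for $T\le L+1$. Put $r=\delta^{1/k}$, so that $r^m=\delta^{1/4}$, and fix a small constant $c_0\in(0,1)$.

If $Mr\ge c_0$, then
\[
\area\Lambda(L,\delta)\le b-a\le C(Mr)^m=CM^m\delta^{1/4},
\]
and we are done. So assume $Mr<c_0$.

Cover the products of our cubes with $[L,L+1]$ by at most $Cr^{-m}$ cubes $B$ of side at most $r$ contained in them. Suppose that $B$ contains a point with $d(\varphi_Tx,x)\le\delta$. The diameter of $\Phi(B)$ is at most $CMr$, and $\delta\le r$. For $c_0$ small, $\Phi(B)$ thus lies in the same chart as $x$, and $u=\Phi-x$ is defined on all of $B$. At every point of $B$ with $d(\varphi_Tx,x)\le\delta$ we have $|u|\le C\delta$.

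By Lemma \ref{lem:identity} we may apply Lemma \ref{lem:cube}, with $CM$ in place of $M$. So $B$ contributes at most $CM^2\delta^{1/2}$ to the area, and the total is at most
\[
Cr^{-m}M^2\delta^{1/2}=CM^2\delta^{1/4}.
\]
The last assertion follows by letting $\delta\to0$.
\end{proof}

\section{Global Theory and Persistence}
\label{sec:global}

We first bound the width from above, and then use Theorem \ref{thm:area} to bound it from below in terms of the aperiodic values. An admissible function $G$ has no interior extremum, so it maps $U$ to $[a,b]$. Since $X_G$ has no zeros on the compact set $U$, its periods have a positive lower bound.

\begin{lemma}\label{lem:width}
If $(W,H,[a,b])$ is displaceable and $e$ is the displacement energy of $\{H\le b\}$, then $w(G)\le e$ for every admissible $G$.
\end{lemma}

\begin{proof}
Let $\tau$ be a profile. Put $K(x)=\int_{G(x)}^b\tau\,ds$ on $U$, and extend $K$ by the constant $\int_a^b\tau\,ds$ on $\{H\le a\}$ and by zero on $\{H\ge b\}$. On $G^{-1}(s)$ we have $X_K=-\tau(s)X_G$. Thus all fixed points of the time--one map of $K$ are critical points of $K$. As $\{\tau>0\}$ is an interval, the only critical values are $0$ and $\int_a^b\tau\,ds$. Theorem \ref{thm:selector} gives $\int_a^b\tau\,ds\le e$.
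\end{proof}

\begin{lemma}\label{lem:intervals}
Let $G$ be admissible. Let $\mathcal I$ be a finite family of closed intervals in $[a,b]$ with disjoint interiors, and let $T_I>0$ for $I\in\mathcal I$. Assume that $G$ has no $T_I$--periodic orbit with energy in $I$, and no orbit of period at most $T_I$ whose energy is an endpoint of $I$. Then
\[
\sum_{I\in\mathcal I}T_I|I|\le w(G).
\]
\end{lemma}

\begin{proof}
Choose $\tau_0>0$ smaller than all $T_I$ and all periods of $G$. By compactness, each endpoint of $I$ has a neighborhood containing no energy of an orbit of period at most $T_I$.

Let $\tau=\tau_0$ outside the intervals. Inside $I$ let $\tau$ rise from $\tau_0$ to $T_I$ very close to the left endpoint, remain equal to $T_I$, and return to $\tau_0$ very close to the right endpoint. Finally cut $\tau$ off to zero very close to $a$ and $b$. This is a profile, and its integral exceeds $\sum T_I|I|$ minus an arbitrarily small error.
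\end{proof}

For $T>0$ let $F_T$ be the set of $s\in[a,b]$ such that $H$ is a $C^1$--limit of smooth functions $G$ having no orbit of period at most $T$ in $G^{-1}(s)$. Adding constants shows that $F_T$ is closed. If $s\notin F_T$, then $H$ and all $C^1$--close functions have such an orbit.

\begin{theorem}\label{thm:period}
In the situation of Lemma \ref{lem:width}, the closed set $F_T$ has measure at most $e/T$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:area} and Fubini's theorem, for almost every $T'<T$ the energies of the $T'$--periodic orbits of $H$ form a null set. This set is closed. Let $O$ be its complement in $(a,b)$.

Given $\varepsilon>0$, choose a compact subset of $F_T\cap O$ of measure at least $|F_T|-\varepsilon$, and take the convex hull of its part in each component of $O$. Discarding single points, we get finitely many disjoint closed intervals $I\subset O$ with endpoints in $F_T$ and $\sum|I|\ge|F_T|-\varepsilon$.

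Fix a cutoff function $\chi:\setR\to[0,1]$, equal to $1$ on $[-\frac14,\frac14]$ and supported in $(-\frac12,\frac12)$. Let $r>0$ be smaller than the distances between the endpoints, and than their distances to $a$ and $b$. For each endpoint $s$ choose $G_s$ close to $H$ as in the definition of $F_T$. With $r_s=r$ put
\begin{equation}\label{eq:patch}
G=H+\sum_s\chi\Big(\frac{H-s}{r_s}\Big)(G_s-H).
\end{equation}
If the $G_s$ are close enough to $H$, then $G$ is admissible and agrees with $G_s$ near $G^{-1}(s)$. By Lemma \ref{lem:growth}(ii) and compactness, $G$ also has no $T'$--periodic orbit with energy in one of the intervals. Lemmas \ref{lem:intervals} and \ref{lem:width} give $T'(|F_T|-\varepsilon)\le e$. Let $\varepsilon\to0$ and $T'\to T$.
\end{proof}

The constant is sharp. For $H=\pi|x|^2$ on $\setR^{2n}$ we have $e=b$ and $F_T=[a,b]$ for all $T<1$, and $a>0$ is arbitrary.

Theorem \ref{thm:period} already shows that $\{\rho=0\}$ has measure zero. To say more we use the full strength of Theorem \ref{thm:area}. It implies that most short intervals between aperiodic values can be crossed at a height comparable to $\log(1/|I|)$.

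\begin{lemma}\label{lem:gaps}
Let $A\ge0$ and let $G$ be admissible. Let $\mathcal I$ be a finite family of closed intervals in $[a,b]$ with disjoint interiors. Assume for each $I\in\mathcal I$ that the endpoints of $I$ are aperiodic values of $G$, and that
\begin{equation}\label{eq:close}
|G-H|+|dG-dH|\le A|I|\quad\text{on }G^{-1}(I).
\end{equation}
Then
\[
\sum_{I\in\mathcal I}|I|\log\frac1{|I|}\le C\,(1+w(G)),
\]
where $C$ may depend on $A$, but not on $G$ or $\mathcal I$.
\end{lemma}

\begin{proof}
The intervals longer than $\frac12$ contribute at most $(b-a)\log2$. For $j\ge1$ let $\mathcal I_j$ be the set of intervals with $2^{-j-1}<|I|\le2^{-j}$. Put $L_j=\kappa j$, where $\kappa>0$ is chosen below. Call $I\in\mathcal I_j$ {\em blocked} if for every $T\in[L_j,L_j+1]$ the function $G$ has a $T$--periodic orbit with energy in $I$.

If $I\in\mathcal I_j$ is blocked, then (\ref{eq:close}) and Lemma \ref{lem:growth}(ii) give
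\[
I\times[L_j,L_j+1]\subset\Lambda(L_j,\delta_j),\qquad\delta_j=Ce^{CL_j}2^{-j}.
\]
By Theorem \ref{thm:area} the blocked intervals in $\mathcal I_j$ have total length at most $Ce^{C\kappa j}2^{-j/4}$. The constants here do not depend on $\kappa$, so we can choose $\kappa$ to make this at most $C2^{-j/8}$. All blocked intervals together then contribute at most $C\sum_j(j+1)2^{-j/8}\le C$.

If $I\in\mathcal I_j$ is not blocked, choose $T_I\in[L_j,L_j+1]$ such that $G$ has no $T_I$--periodic orbit with energy in $I$. Then $T_I\ge\kappa j\ge\frac\kappa2\log(1/|I|)$. By Lemma \ref{lem:intervals} these intervals contribute at most $2w(G)/\kappa$.
\end{proof}

If $E\subset[a,b]$ is finite and contains $a$ and $b$, its {\em gaps} are the closed intervals between consecutive points. Integrating over each gap gives
\begin{equation}\label{eq:entropy}
\int_a^b\log\frac1{\dist(s,E)}\,ds=\sum_{\text{gaps }I}|I|\log\frac1{|I|}+(1+\log2)(b-a).
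\end{equation}

\begin{theorem}\label{thm:carleson}
Assume that $w(H)<\infty$, and let $\A$ be the union of $\{a,b\}$ with the closure of the set of aperiodic values. Then
\[
\int_a^b|\log\dist(s,\A)|\,ds<\infty .
\]
Equivalently, $\A$ has measure zero and its complementary intervals $I$ satisfy the Beurling--Carleson condition $\sum|I|\,\big|\log|I|\big|<\infty$.
\end{theorem}

\begin{proof}
Choose finite sets $E_1\subset E_2\subset\cdots$, consisting of $a$, $b$ and aperiodic values, whose union is dense in $\A$. Apply Lemma \ref{lem:gaps} with $G=H$ to the gaps of $E_i$ that contain neither $a$ nor $b$. Each of the at most two remaining gaps contributes less than $1$. So (\ref{eq:entropy}) is bounded independently of $i$. The integrands increase with $i$ and are bounded below by $-\log(b-a)$. Monotone convergence finishes the proof.
\end{proof}

We now come to the main result. It replaces the distance to the aperiodic levels of $H$ by the distance to all aperiodic hypersurfaces.

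\begin{theorem}\label{thm:main}
If $(W,H,[a,b])$ is displaceable, then
\[
\int_a^b|\log\rho(s)|\,ds<\infty .
\]
In particular $\{\rho>0\}$ is an open subset of full measure in $[a,b]$.
\end{theorem}

\begin{proof}
Fix $\varepsilon>0$ and put $\rho_\varepsilon=\rho+\varepsilon$. Choose a point $s_1$ at which $\rho_\varepsilon$ is minimal, and remove from $[a,b]$ the open set of all $s$ with $|s-s_1|^2<\rho_\varepsilon(s)$. Choose $s_2$ minimizing $\rho_\varepsilon$ on the remaining compact set, and continue in the same way. The chosen points are $\sqrt\varepsilon$--separated, so the process ends with a finite set $E_0$. The values $\rho_\varepsilon(s_i)$ are nondecreasing. Hence
\begin{align}
\rho_\varepsilon(s)&\le|s-s'|^2&&\text{for distinct }s,s'\in E_0,\label{eq:separated}\\
\dist(s,E_0)^2&\le\rho_\varepsilon(s)&&\text{for all }s\in[a,b].\label{eq:maximal}
\end{align}
Let $E=E_0\cup\{a,b\}$. By (\ref{eq:maximal}), (\ref{eq:entropy}) and monotone convergence as $\varepsilon\to0$, it suffices to bound $\sum|I|\log(1/|I|)$ over the gaps of $E$ independently of $\varepsilon$.

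Let $r_0\in(0,\frac14)$ be a small constant. Call a gap $I$ {\em good} if $|I|\le r_0$ and $\dist(I,\{a,b\})\ge|I|$. The gaps longer than $r_0$ contribute at most $(b-a)\log(1/r_0)$. Among the gaps with $2^{-j-1}<|I|\le2^{-j}$, at most eight violate the second condition. So the gaps that are not good contribute a bounded amount.

Let $s$ be an endpoint of a good gap $I$, and let $r_s\le|I|$ be the length of the shorter of the two gaps adjacent to $s$. If the other gap ends at $a$ or $b$, it is at least as long as $I$. Thus $r_s$ is always the distance from $s$ to another point of $E_0$, and (\ref{eq:separated}) gives $\rho(s)<r_s^2$. We can therefore choose $G_s$ with $\|G_s-H\|_{C^1}<r_s^2$ and with no periodic orbit in $G_s^{-1}(s)$.

Define $G$ by (\ref{eq:patch}), summing over the endpoints of the good gaps. The term belonging to $s$ is supported in the interior of
\[
U_s=H^{-1}(J_s),\qquad J_s=[s-r_s/2,\,s+r_s/2].
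\]
The intervals $J_s$ lie in $(a,b)$ and have disjoint interiors. On $U_s$ we have
\[
|G-H|\le r_s^2,\qquad|G-H|+|dG-dH|\le Ar_s,
\]
where $A$ depends only on $\chi$ and $\sup_U|dH|$. Choose $r_0$ with $Ar_0<\min_U|dH|$. Then $G$ is admissible.

Since $G$ has no critical points and equals $H$ on $\partial U_s$, it maps $U_s$ into $J_s$. It follows that $G^{-1}(s)\subset U_s$. On $G^{-1}(s)$ we then have $|H-s|\le r_s^2<r_s/4$, so $G=G_s$ near this level. Thus $s$ is an aperiodic value of $G$.

A good gap $I$ meets $J_s$ only if $s$ is an endpoint of $I$, and in that case $r_s\le|I|$. Hence (\ref{eq:close}) holds for every good gap. By Lemmas \ref{lem:gaps} and \ref{lem:width} the good gaps contribute at most $C(1+e)$.
\end{proof}

The critical values of a proper smooth function form a closed null set. Exhausting the regular values by compact intervals gives the following.

\begin{corollary}\label{cor:euclidean}
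Let $H:\setR^{2n}\to\setR$ be proper and smooth. There is an open dense set of full measure in $H(\setR^{2n})$, consisting of regular values $s$, such that $H^{-1}(s)$ and all smooth hypersurfaces sufficiently $C^1$--close to it carry a closed characteristic.
\end{corollary}

These results also weaken the stability hypothesis for a single hypersurface. Suppose that $(W,H,[a,b])$ is displaceable and that the levels $Z_{a+1/\log j}$ have conjugate characteristic foliations for all large integers $j$. This countable set of energies violates the Beurling--Carleson condition, because $\sum1/(j\log j)$ diverges. By Lemma \ref{lem:width} and Theorem \ref{thm:carleson}, all these levels carry a closed characteristic.

\section{Magnetic Flows}
\label{sec:magnetic}

Theorem \ref{thm:carleson} only needs the width of $H$ itself to be finite. As an application we verify this for convex Hamiltonians, with no assumption of displaceability.

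Let $Q$ be a closed connected manifold and $\sigma$ a closed $2$--form on $Q$. Let $W=T^*Q$ carry the canonical symplectic form twisted by $\sigma$. Let $H$ be a Tonelli Hamiltonian, that is, fiberwise superlinear with positive definite fiberwise Hessian. Write $\mathcal L$ for its Lagrangian and $\mathcal E$ for the energy on $TQ$. All values above $e_0=\max_q\mathcal E(q,0)$ are regular.

Let $\M$ be the space of pairs $z=(x,T)$, where $x$ is a contractible $W^{1,2}$--loop in $Q$ and $T>0$. Let $\widetilde\M$ be the covering in which $x$ is equipped with a capping disk $\bar x$, two disks being identified if they have the same $\sigma$--area. On $\widetilde\M$ we have the free period action
\[
\Act_s(z)=T\int_0^1\big(\mathcal L(x,\dot x/T)+s\big)\,dt+\int_{\bar x}\sigma ,
\]
with the sign of the twist chosen to match. The Ma\~n\'e critical value is
\[
c=\sup\{s\;:\;\Act_s\text{ takes a negative value}\}\in[e_0,\infty].
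\]

Fix $e_0<a'<a<b<c$ and a smooth $z_1\in\widetilde\M$ with $\Act_b(z_1)<0$. As usual we make $\mathcal L$ quadratic at infinity, without changing it near $\{\mathcal E\le b\}$ or along $z_1$. Give $\M$ the product of the $W^{1,2}$--metric and the Euclidean metric on $(0,\infty)$. We use the following standard facts \cite{abbondandolo,ab}.
\begin{enumerate}
\item[(a)] The gradient $\nabla\Act_s$ descends to a locally Lipschitz vector field on $\M$. Its zeros are the contractible $T$--periodic orbits of energy $s$, and $\partial_T\Act_s=s-\int_0^1\mathcal E(x,\dot x/T)\,dt$.
\item[(b)] A sequence in $\M$ with $\nabla\Act_s\to0$, whose periods lie in a compact subset of $(0,\infty)$, has a convergent subsequence.
\end{enumerate}
Since $\partial_s\Act_s=T$, statement (b) also holds when $s$ varies in a compact interval.

A short loop has a small capping disk, and we write $\Act^0_s$ for the action computed with this disk. Convexity of $\mathcal L$ and the isoperimetric inequality give
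\[
\Act^0_s(z)\ge c_1\frac{\len(x)^2}{T}+(s-e_0)T-c_2\len(x)^2
\]
with positive constants $c_1,c_2$. Hence there are $\ell,c_3>0$ such that
\begin{equation}\label{eq:short}
\Act^0_s(z)\ge c_3(\len(x)+T)\qquad\text{if }\len(x)\le\ell\text{ and }s\ge a'.
\end{equation}
At energies in $[a',b]$ both the speed and the period are bounded below. So we may assume that all periodic orbits with these energies are longer than $\ell$.

\begin{lemma}\label{lem:magnetic}
For $[a,b]\subset(e_0,c)$ the width $w(H)$ is finite.
\end{lemma}

\begin{proof}
Put $\alpha=c_3\ell/2$. On $\M\times[a',b]$ define $\beta(z,s)=\min(\Act^0_s(z),\alpha)$ if $\len(x)\le\ell$, and $\beta=\alpha$ otherwise. By (\ref{eq:short}), $\beta=\alpha$ near $\{\len(x)=\ell\}$, so $\beta$ is locally Lipschitz.

If $\partial_T\Act_s\ge-1$, then (a) gives $\int_0^1|\dot x|^2dt\le CT^2$. For small $T$ this implies $\len(x)\le CT$ and $\Act^0_s\le CT$. Hence there is $T_0>0$ with
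\begin{equation}\label{eq:smallT}
T\le T_0\ \text{ and }\ \partial_T\Act_s\ge-1\quad\Longrightarrow\quad\beta\le\alpha/4 .
\end{equation}
Let $z_0$ be a constant loop with its small disk and with $\Act_b(z_0)\le\alpha/4$. Fix a path $\gamma$ in $\widetilde\M$ from $z_0$ to $z_1$, and let $\mu=\max_\gamma\Act_b$. We show that $w(H)\le\mu$.

Suppose that $\tau$ is a profile with $\int_a^b\tau\,ds>\mu$. Extend it by zero to $[a',b]$ and put
\[
h(s)=\int_a^s\tau(s')\,ds',\qquad J(z,s)=\Act_s(z)-h(s).
\]
Then $\partial_sJ=T-\tau(s)$. Choose locally Lipschitz cutoff functions $\eta,\nu:\M\times[a',b]\to[0,1]$ as follows. We require $\eta=0$ where $\beta\le\alpha/2$ and $\eta=1$ where $\beta\ge3\alpha/4$. We require $\nu=0$ where $\beta\le\alpha/4$ or $s=a'$, and $\nu=1$ where $\beta\ge\alpha/2$ and $s\ge a$. Consider the bounded vector field
\[
-\frac{\nu\,Y}{\sqrt{1+|Y|^2}},\qquad Y=\big(\nabla\Act_s,\ \eta\,(T-\tau(s))\big).
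\]
Its flow exists for all positive times. Indeed, $T$ does not decrease while $T\le T_0$, by (\ref{eq:smallT}), and $s$ does not increase where $\tau=0$, in particular near $b$. We lift the flow to $\widetilde\M\times[a',b]$. Along it
\[
\frac{dJ}{dt}=-\frac{\nu D}{\sqrt{1+|Y|^2}},\qquad D=|\nabla\Act_s|^2+\eta\,(T-\tau(s))^2\ge|Y|^2 .
\]
The set $\{s\le a\}$ is forward invariant. So is $\{\beta\le\alpha/2\}$, because there $s$ is constant and $\Act^0_s$ does not increase.

We claim that $D$ has a positive lower bound on $\{s\ge a,\ \beta\ge\alpha/2\}$. Take a sequence in this set with $D\to0$. By (\ref{eq:smallT}) eventually $T\ge T_0$. The periods are also bounded above. If $\beta<\alpha$ this follows from (\ref{eq:short}), and if $\beta=\alpha$ then $\eta=1$ and $T-\tau(s)\to0$. By (b) a subsequence converges to a $T$--periodic orbit of some energy $s\in[a,b]$. This orbit is longer than $\ell$, so $\eta=1$ near it, and therefore $T=\tau(s)$. This contradicts the definition of a profile and proves the claim. Thus on this set $J$ decreases at a rate of at least some $c_4>0$.

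Let $\mathcal B\subset\widetilde\M\times[a',b]$ consist of the points whose loop has length $\ell$ and carries its small disk. On $\mathcal B$ we have $\beta=\alpha$ and $J\ge\alpha-h(b)$, and on $\mathcal B\cap\{s\le a\}$ we have $J\ge\alpha$.

Apply the flow to the path $\gamma\times\{b\}$, on which $J\le\mu-h(b)<0$. The endpoint $(z_0,b)$ does not move. By (\ref{eq:short}), $z_1$ is not a loop of length at most $\ell$ with its small disk. The trajectory of $(z_1,b)$ has $J<-h(b)$, so it never meets $\mathcal B$. Hence at every time $t$ some point of the deformed path lies on $\mathcal B$.

This point has $\beta=\alpha$, and it has $s>a$ because $J<0$. By forward invariance, its trajectory stayed in $\{s\ge a,\ \beta\ge\alpha/2\}$ up to time $t$. Therefore
\[
\alpha-h(b)\le J\le\mu-h(b)-c_4t,
\]
which is impossible for large $t$.
\end{proof}

\begin{theorem}\label{thm:magnetic}
Let $H$ be a Tonelli Hamiltonian on a twisted cotangent bundle of a closed connected manifold. For every $[a,b]\subset(e_0,c)$, the closure of the aperiodic values in $[a,b]$ has measure zero and satisfies the Beurling--Carleson condition. In particular:
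\begin{enumerate}
\item[(i)] An open dense set of energies in $(e_0,c)$, of full measure, carries periodic orbits.
\item[(ii)] If $\sigma=0$, the same is true of the whole range of $H$.
\item[(iii)] For every Riemannian metric on $S^2$ or $T^2$ there is an open dense set of numbers $\varkappa>0$, of full measure, that are the constant geodesic curvature of a closed immersed curve.
\end{enumerate}
\end{theorem}

\begin{proof}
The first assertion and (i) follow from Lemma \ref{lem:magnetic} and Theorem \ref{thm:carleson}.

Let $\sigma=0$. Every level above $c$ carries a periodic orbit \cite{contreras,abbondandolo}. If $b<e_0$, then $\{H\le b\}$ misses the fibers over some nonempty open set of $Q$. It is displaced by translation along a large multiple of $df$, where $f$ is a function on $Q$ with all its critical points in that open set. So Theorem \ref{thm:main} applies to the regular values below $e_0$, and (ii) follows.

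For (iii) let $H=\frac12|p|^2$ and let $\sigma$ be the area form. Then $e_0=0$, and the orbits of energy $s$ project to the curves of geodesic curvature $1/\sqrt{2s}$ for the appropriate orientation. Moreover $c=\infty$. On $S^2$ a constant loop has capping disks of arbitrarily negative area. On $T^2$ a suitably oriented circle of large radius in the universal cover has negative action, since area grows faster than length. Now apply (i).
\end{proof}

\end{document}
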